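\documentclass{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\oo}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbf{r}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\img}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{mcor}{Corollary}
\renewcommand{\theenumi}{\roman{enumi}}

\title{Length Inequalities in Dimension Three via Complete Intersections}
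\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a regular local ring of dimension three that contains a field or is unramified. We show that a lower bound for the length of a homological construction on an $R$-module $M$ of finite length, linear in $\ell(M)$, holds for all $M$ as soon as it holds for complete intersections. No smoothability is assumed. As an application, we prove that $\ell(I/I^2)\geq 3\,\ell(R/I)$ for every ideal of finite colength and that $\ell(R/\Fitt_0(M))\geq\ell(M)$. We also give sharp lower bounds for the lengths of all Koszul homology modules. The principle fails in dimension four.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classical way to estimate an invariant of a finite scheme is to deform the scheme to a set of distinct points and use semicontinuity. On a smooth surface this is always possible. For subschemes it is a theorem of Fogarty \cite{Fog}, and for modules it goes back to the work of Motzkin and Taussky on commuting matrices \cite{MT}. On a threefold it is not possible in general, as Iarrobino showed \cite{Iar1}: there are nonsmoothable subschemes of $\mathbb{A}^3$ of length $78$ \cite{Iar2}. Their existence comes from a dimension count and little is known about them, see the survey \cite{Jel}.

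Our subject is the fate of the resulting inequalities when the deformation does not exist. Let $I$ be an ideal of finite colength in a regular local ring $R$ of dimension $d$ containing a field, and write $\ell$ for length. If $R/I$ is smoothable, then semicontinuity gives
\begin{equation}\label{eq:conormal}
\ell(I/I^2)\geq d\cdot\ell(R/I).
\end{equation}
It gives similar bounds for Koszul homology, for Fitting ideals and for Tor modules. In high dimension such bounds can fail. For instance, the Gorenstein algebra with Hilbert function $(1,6,6,1)$ of Iarrobino and Emsalem \cite{IE} has $\ell(I/I^2)=76<84$. This leaves two problems in the first dimension where nonsmoothable schemes occur:
\begin{enumerate}
\item Decide whether \eqref{eq:conormal} holds for every ideal of finite colength when $d=3$;
\item Decide whether any inequality of this kind can fail when $d=3$.
\end{enumerate}

The earlier results known to us concern special classes of ideals, or sums of lengths. Herzog \cite{Her} treated the conormal module of Gorenstein ideals of height three, and Huneke \cite{Hun} the Koszul homology of ideals in the linkage class of a complete intersection. The relations between these modules in height three were studied by Vasconcelos \cite{Vas}. The equality $\ell(R/\Fitt_0(M))=\ell(M)$ is known for modules with $g$ generators and $g+d-1$ relations, see \cite{BV}. For arbitrary modules, Walker's proof in \cite{Wal} shows that $\sum_i\ell(\Tor_i^R(M,M))\geq2^d\,\ell(M)$ when $2$ is invertible, but it does not bound the individual terms.

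We call a regular local ring of dimension three \emph{admissible} if its completion is isomorphic to $\oo[[x,y]]$ for some discrete valuation ring $\oo$. By Cohen's structure theorem \cite[Theorem 29.7]{Mat}, this holds if the ring contains a field or is unramified. Our first result answers Problem (i).

\begin{thmintro}\label{thmA}
Let $(R,\mm)$ be an admissible regular local ring of dimension three. Let $I=(f_1,\dots,f_m)$ be an $\mm$-primary ideal and let $M$ be an $R$-module of finite length. Then, for all $i\geq0$ and $k\geq1$:
\begin{itemize}
\item $\ell(I/I^2)\geq3\,\ell(R/I)$ and, more generally, $\ell(R/I^k)\geq\binom{k+2}{3}\ell(R/I)$;
\item the Koszul homology satisfies $\ell(H_i(f_1,\dots,f_m;R))\geq\binom{m-3}{i}\ell(R/I)$;
\item $\ell(R/\Fitt_0(M))\geq\ell(M)$;
\item $\ell(\Tor_i^R(M,M))\geq\binom3i\ell(M)$ and $\ell(\Sym^k_RM)\geq\ell(M)$.
\end{itemize}
\end{thmintro}

These bounds are proved in Section \ref{sec:ineq}. All of them are attained by complete intersections. In mixed characteristic we obtain, in particular, the following statement about the Iwasawa algebra in two variables.

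\begin{mcor}
If $M$ is a module of finite cardinality over $R=\zz_p[[x,y]]$, then $\#M\leq\#\big(R/\Fitt_0(M)\big)$.
\end{mcor}

Theorem \ref{thmA} comes from a general principle, which answers Problem (ii). A \emph{homological construction} $\Phi$ takes a free complex $F$ of length three, forms a new free complex from it by universal polynomial formulas, and returns one homology module of the result. The precise conditions are in Definition \ref{def:constr}.

\begin{thmintro}\label{thmB}
Let $\Phi$ be a homological construction and let $c\geq0$ be a real number. Suppose that
$$\ell(\Phi(F))\geq c\cdot\ell(H_0(F))$$
whenever $F$ resolves the quotient of a three-dimensional regular local ring by a system of parameters. Then the same inequality holds whenever $F$ resolves a module of finite length over an admissible ring.
\end{thmintro}

The analogous statement in dimension four is false, see Section \ref{sec:four}. Our argument does not cover the ramified regular local rings that are not admissible.

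The proof replaces the missing smoothing by a family of a different kind. Its generic member is zero, and its members in codimension one are complete intersections.

\begin{thmintro}\label{thmC}
Let $\oo$ be a discrete valuation ring and let $M\neq0$ be an $\oo[x,y]$-module of finite length on which $x$ and $y$ act nilpotently. There are a normal Noetherian local domain $\Lambda$, a local homomorphism $\gamma\colon\Lambda\to\oo$, an element $\Delta\in\Lambda$ and a complex $K$ of finite free $\Lambda[x,y]$-modules, of length three, such that:
\begin{itemize}
\item $K\otimes_\Lambda\oo$ resolves $M$, and $\ell(M)=\ord\gamma(\Delta)$;
\item for every prime $\pp\subset\Lambda$ of height one, $K\otimes_\Lambda\Lambda_\pp$ resolves a module of length $\ord_\pp\Delta$ over $\Lambda_\pp$ which is locally a complete intersection.
\end{itemize}
\end{thmintro}

Here \emph{locally a complete intersection} means that each nonzero localization at a maximal ideal is the quotient of the local ring by a system of parameters. In this family an inequality between lengths becomes a divisibility relation in $\Lambda$, and in a normal domain divisibility can be tested in codimension one.

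Some of the ingredients are borrowed. Measuring lengths by determinantal divisors is an idea of MacRae \cite{Mac} and of Knudsen and Mumford \cite{KM}. The matrices of Section \ref{sec:fam} are modelled on the description of points in the plane by commuting matrices, as in \cite{Nak}. The count by Jordan type in Appendix \ref{apdx} is the standard one for nilpotent commuting varieties, see \cite{Bar}.

\section{Families of Homotopy Commuting Matrices}\label{sec:fam}

All rings are commutative. Two commuting endomorphisms of a torsion module over a discrete valuation ring lift to a free presentation, where they commute up to homotopy. We record this structure over an arbitrary base.

\begin{defi}
A \emph{homotopy pair} of size $a$ over a ring $\Lambda$ is a sextuple $w=(\delta,X_0,Y_0,X_1,Y_1,h)$ of $a\times a$ matrices over $\Lambda$ such that
\begin{equation}\label{eq:pair}
\delta X_1=X_0\delta,\qquad \delta Y_1=Y_0\delta,\qquad [X_0,Y_0]=\delta h,\qquad [X_1,Y_1]=h\delta,
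\end{equation}
and such that, in $\Lambda[s,t]$,
\begin{equation}\label{eq:det}
\det(1+sX_0+tY_0)=\det(1+sX_1+tY_1).
\end{equation}
\end{defi}

Homotopy pairs of size $a$ are the points of an affine scheme $W_a$ of finite type over $\zz$. By \eqref{eq:pair}, the matrices $X_0,Y_0$ induce commuting endomorphisms of $\coker\delta$, and $X_1,Y_1$ induce commuting endomorphisms of $\ker\delta$. Thus both are $\Lambda[x,y]$-modules. We write
$$M(w)=\coker\delta,\qquad \Delta=\det\delta,\qquad p=\det(x-X_0),\qquad q=\det(y-Y_0).$$
By \eqref{eq:det} we also have $p=\det(x-X_1)$ and $q=\det(y-Y_1)$.

Let $E_0$ and $E_1$ be two copies of $\Lambda[x,y]^a$, and set $u_j=x-X_j$ and $v_j=y-Y_j$. Consider the sequence
$$K(w):\quad 0\longrightarrow E_1\stackrel{d_3}{\longrightarrow}E_0\oplus E_1\oplus E_1\stackrel{d_2}{\longrightarrow}E_0\oplus E_0\oplus E_1\stackrel{d_1}{\longrightarrow}E_0\longrightarrow0,$$
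where
$$d_3=\begin{pmatrix}\delta\\ v_1\\ -u_1\end{pmatrix},\qquad
d_2=\begin{pmatrix}-v_0&\delta&0\\ u_0&0&\delta\\ h&-u_1&-v_1\end{pmatrix},\qquad
d_1=\begin{pmatrix}u_0&v_0&\delta\end{pmatrix}.$$
The equations \eqref{eq:pair} say that $K(w)$ is a complex. Its formation commutes with base change.

\begin{lema}\label{lem:K}
Let $w$ be a homotopy pair over $\Lambda$.
\begin{enumerate}
\item If $\Delta$ is a nonzerodivisor, then $K(w)$ is a free resolution of $M(w)$ over $\Lambda[x,y]$.
\item The complex $K(w)$ becomes exact after inverting any one of $\Delta$, $p$, $q$.
\end{enumerate}
\end{lema}

\begin{proof}
We use the following observation. Suppose that a complex splits as a graded module into $E\oplus C$, and that the component $E_{j+1}\to C_j$ of the differential $d$ is bijective for all $j$. Then $d$ is injective on $E$ and the complex equals $E\oplus d(E)$, so it is exact.

If $\Delta$ is a nonzerodivisor, then $\delta\colon E_1\to E_0$ is injective. Let $E\subset K(w)$ be the sum of all the copies of $E_1$, and let $C$ be the sum of the submodules $\delta E_1$ of all the copies of $E_0$. By \eqref{eq:pair}, $E\oplus C$ is a subcomplex, and it is exact by the observation. The quotient is the Koszul complex of the commuting operators $x-X_0$ and $y-Y_0$ on $\coker(\delta)\otimes_\Lambda\Lambda[x,y]$, which resolves $M(w)$. This proves (i), and also (ii) for $\Delta$.

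Now invert $p$, so that $u_0$ and $u_1$ are invertible. Let $E$ consist of the first summand in degree $1$, the first two summands in degree $2$, and the term of degree $3$. Let $C$ be the sum of the other summands. The components of the differential from $E$ to $C$ are
$$u_0,\qquad\begin{pmatrix}u_0&0\\ h&-u_1\end{pmatrix},\qquad -u_1,$$
so the observation applies. For $q$, take instead the second summand in degree $1$ and the first and third summands in degree $2$.
\end{proof}

\begin{lema}\label{lem:lift}
Let $\oo$ be a discrete valuation ring with uniformizer $\pi$, and let $M\neq0$ be an $\oo[x,y]$-module of finite length on which $x$ and $y$ act nilpotently. Then $M\simeq M(w)$ for a homotopy pair $w$ of some size $a$ over $\oo$ with $\Delta\neq0$, and with $p\equiv x^a$ and $q\equiv y^a$ modulo $\pi$.
\end{lema}

\begin{proof}
The module $M$ is supported at $(\pi,x,y)$, so it has finite length over $\oo$. Choose a minimal presentation $0\to\oo^a\stackrel{\delta}{\to}\oo^a\to M\to0$ and lifts $X_0,Y_0$ of the actions of $x,y$. These lifts preserve $\img\delta$, and $[X_0,Y_0]$ maps $\oo^a$ into $\img\delta$. Hence the matrices
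\begin{equation}\label{eq:solve}
X_1=\delta^{-1}X_0\delta,\qquad Y_1=\delta^{-1}Y_0\delta,\qquad h=\delta^{-1}[X_0,Y_0]
\end{equation}
have entries in $\oo$. They satisfy \eqref{eq:pair} and \eqref{eq:det}. Modulo $\pi$, the matrices $X_0$ and $Y_0$ describe the actions of $x$ and $y$ on $M/\pi M$, so they are nilpotent.
\end{proof}

\section{Divisors and Complete Intersections}\label{sec:div}

By \eqref{eq:solve}, the open subscheme $\Delta\neq0$ of $W_a$ is smooth over $\zz$, of relative dimension $3a^2$. In this section we show that only complete intersections occur along the divisors of its closure.

Let $\kappa$ be an algebraically closed field. A $\kappa[x,y]$-module of finite length is \emph{cocyclic} if its $\kappa$-dual is cyclic, that is, if its socle has dimension one at each point of its support. We call it \emph{good} if it is both cyclic and cocyclic; the zero module is good. A homotopy pair over a field is \emph{bad} if, over the algebraic closure, one of the modules $\ker\delta$ and $\coker\delta$ is not good. The bad points form a constructible subset of $W_a$.

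\begin{prop}\label{prop:bad}
For every algebraically closed field $\kappa$, the set of bad points of $W_a(\kappa)$ has dimension at most $3a^2-2$.
\end{prop}

\begin{proof}
Fix the corank $n\geq1$ of $\delta$. The matrices of this corank form a variety of dimension $a^2-n^2$. Fix one of them, and put $A=\ker\delta$, $C=\img\delta$ and $B=\coker\delta$. Split the source of $\delta$ as $A\oplus C$ and its target as $C\oplus B$, so that $\delta$ is the identity on $C$. The equation $\delta X_1=X_0\delta$ says that
$$X_1=\begin{pmatrix}X_A&*\\0&X_C\end{pmatrix},\qquad X_0=\begin{pmatrix}X_C&*\\0&X_B\end{pmatrix}.$$
Apart from $X_A$ and $X_B$, these matrices depend on $(a-n)^2+2n(a-n)=a^2-n^2$ parameters. The same holds for $Y_1$ and $Y_0$.

The pairs $(X_A,Y_A)$ and $(X_B,Y_B)$ commute. Cancelling the factor $\det(1+sX_C+tY_C)$ in \eqref{eq:det} gives
$$\det(1+sX_A+tY_A)=\det(1+sX_B+tY_B).$$
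At a bad point, Lemma \ref{lem:two} shows that these four matrices depend on at most $2n^2-2$ parameters. Finally, two choices of $h$ differ by a matrix $h'$ with $\delta h'=h'\delta=0$, that is, by an element of $\Hom_\kappa(B,A)$. The total dimension is therefore at most
$$(a^2-n^2)+2(a^2-n^2)+(2n^2-2)+n^2=3a^2-2.\qedhere$$
\end{proof}

\begin{lema}\label{lem:ci}
Let $w$ be a homotopy pair with $\Delta\neq0$ over a discrete valuation ring $\oo$. If its reduction to the residue field is not bad, then $M(w)$ is locally a complete intersection over $\oo[x,y]$.
\end{lema}

\begin{proof}
Let $\pi$ be a uniformizer and let $\nn$ be a maximal ideal in the support of $M(w)$. Put $S=\oo[x,y]_\nn$, $\bar S=S/\pi S$ and $M=M(w)_\nn$. The rings $S$ and $\bar S$ are regular, of dimensions three and two. The kernel and the cokernel of $\delta$ modulo $\pi$, localized at $\nn$, are
$$A=(0:_M\pi)\qquad\text{and}\qquad B=M/\pi M.$$

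Betti numbers are preserved by flat local homomorphisms, so those of $A$ and $B$ over $\bar S$ can be computed over the algebraic closure of $\oo/\pi\oo$. There both modules are cyclic and cocyclic. Hence $\beta_0=\beta_2=1$, and $\beta_1=2$ because the alternating sum vanishes.

By Nakayama's lemma, $M\simeq S/J$ for some ideal $J$. Tensoring $0\to J\to S\to M\to0$ with $\bar S$ gives an exact sequence
$$0\longrightarrow A\longrightarrow J/\pi J\longrightarrow J\bar S\longrightarrow0.$$
Here $A$ has one generator, and $J\bar S$ has two because $\bar S/J\bar S=B$. So $J$ is generated by three elements. Since it has finite colength, they form a system of parameters.
\end{proof}

Now regard the entries of $\delta,X_0,Y_0$ as $3a^2$ independent variables, and let
$$U=\zz[\delta,X_0,Y_0][\Delta^{-1}].$$
Define $X_1,Y_1,h$ by \eqref{eq:solve}. Let $D\subset U$ be the subring generated by the entries of the six matrices, and let $\bar D$ be its normalization. Since $U$ is normal, we have $\bar D\subset U$. Since $D$ is a finitely generated $\zz$-algebra, $\bar D$ is finite over $D$. The six matrices form a homotopy pair over $D$, which defines a closed immersion $\Spec D\to W_a$.

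\begin{prop}\label{prop:height}
If $\pp\subset\bar D$ is a prime of height one, then its image in $W_a$ is not bad.
\end{prop}

\begin{proof}
The fraction field of $\bar D$ has transcendence degree $3a^2$ over $\mathbb{Q}$. By the dimension formula \cite[Theorem 15.6]{Mat}, the residue field $\kappa(\pp)$ has transcendence degree $3a^2-1$ over its prime field $\kappa_0$ if $\pp\cap\zz=0$, and $3a^2$ otherwise. The residue field of the image of $\pp$ has the same transcendence degree, because $\bar D$ is finite over $D$. So the closure of this image in $W_a\otimes\kappa_0$ has dimension at least $3a^2-1$. If the image were bad, then by constructibility a dense open subset of its closure would consist of bad points. This contradicts Proposition \ref{prop:bad}.
\end{proof}

We can now prove a more precise form of Theorem \ref{thmC}.

\begin{teo}\label{teo:family}
Let $\oo$ and $M$ be as in Lemma \ref{lem:lift}. There are a normal Noetherian local domain $(\Lambda,\mm_\Lambda)$, a local homomorphism $\gamma\colon\Lambda\to\oo$, and a homotopy pair $w$ of size $a$ over $\Lambda$ such that:
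\begin{enumerate}
\item $\gamma(\Delta)\neq0$ and $M(w)\otimes_\Lambda\oo\simeq M$;
\item $M(w)\otimes_\Lambda\Lambda_\pp$ is locally a complete intersection for every prime $\pp$ of height one;
\item $p\equiv x^a$ and $q\equiv y^a$ modulo $\mm_\Lambda$.
\end{enumerate}
\end{teo}

\begin{proof}
The homotopy pair of Lemma \ref{lem:lift} defines a homomorphism $\gamma$ from $U$ to the fraction field of $\oo$, and $\gamma(D)\subset\oo$. As $\oo$ is integrally closed, $\gamma(\bar D)\subset\oo$. Let $\Lambda$ be the localization of $\bar D$ at the preimage of $\pi\oo$, and let $w$ be the homotopy pair induced from $D$. Items (i) and (iii) follow from Lemma \ref{lem:lift}. Item (ii) follows from Proposition \ref{prop:height} and Lemma \ref{lem:ci}.
\end{proof}

Theorem \ref{thmC} follows by taking $K=K(w)$. Indeed, Lemma \ref{lem:K}(i) applies over $\oo$ and over each $\Lambda_\pp$, and over a discrete valuation ring the length of $\coker\delta$ is the order of $\det\delta$.

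\section{Homological Constructions}\label{sec:constr}

Fix $\rr=(r_0,r_1,r_2,r_3)$. A \emph{complex of format} $\rr$ over a ring $S$ is a complex
$$F:\quad0\longrightarrow S^{r_3}\stackrel{d_3}{\longrightarrow}S^{r_2}\stackrel{d_2}{\longrightarrow}S^{r_1}\stackrel{d_1}{\longrightarrow}S^{r_0}\longrightarrow0.$$
Let $A_\rr$ be the polynomial ring over $\zz$ in the entries of $d_1,d_2,d_3$, modulo the entries of $d_1d_2$ and $d_2d_3$. To give $F$ is to give a ring homomorphism $A_\rr\to S$. If $P$ is a complex of $A_\rr$-modules, we write $P(F)=P\otimes_{A_\rr}S$.

\begin{defi}\label{def:constr}
A \emph{homological construction} of format $\rr$ is a rule $\Phi(F)=H_i(P(F))$, where $i$ is an integer and $P$ is a bounded below complex of finite free $A_\rr$-modules, such that:
\begin{enumerate}
\item if $F$ is an exact complex over a field, then $P(F)$ is exact;
\item if $F$ and $F'$ are isomorphic complexes over a ring, then $\Phi(F)\simeq\Phi(F')$.
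\end{enumerate}
\end{defi}

By Nakayama's lemma, (i) implies that $P(F)$ is exact at every prime at which $F$ is exact. In particular, if $F$ resolves a module of finite length over a Noetherian ring, then $\Phi(F)$ has finite length. Note also that $\Phi$ commutes with flat base change.

\begin{rem}\label{rem:module}
Let $N$ be a finitely generated $A_\rr$-module that vanishes at every prime where $d_1$ is surjective. Suppose that the isomorphism class of $N\otimes_{A_\rr}S$ depends only on that of $F$. Then $F\mapsto N\otimes_{A_\rr}S$ is a homological construction: take $i=0$ and let $P$ be a resolution of $N$ by finite free modules.
\end{rem}

The next lemma expresses lengths of homology modules as orders of an ideal.

\begin{lema}\label{lem:ideal}
Let $\Lambda$ be a Noetherian domain and let $\Delta\in\Lambda$ be nonzero. Let $\mathcal{P}$ be a bounded below complex of flat $\Lambda$-modules. Suppose that each $H_j(\mathcal{P})$ is finitely generated and is killed by a power of $\Delta$. Then for each $i$ there is an ideal $\mathfrak{a}\subset\Lambda$ such that
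$$\ell_\oo\big(H_i(\mathcal{P}\otimes_\Lambda\oo)\big)=\min_{f\in\mathfrak{a}}\ord\beta(f)$$
for every homomorphism $\beta\colon\Lambda\to\oo$ to a discrete valuation ring with $\beta(\Delta)\neq0$.
\end{lema}

\begin{proof}
By \cite[III, Lemma 12.3]{Har}, there is a bounded below complex $L$ of finite free $\Lambda$-modules with a quasi-isomorphism $L\to\mathcal{P}$ that remains a quasi-isomorphism after any base change. The complex $L[\Delta^{-1}]$ is exact, hence split exact. So the differential $\partial\colon L_{i+1}\to L_i$ has constant rank $\rho$ on $\Spec\Lambda[\Delta^{-1}]$. Let $\mathfrak{a}$ be the ideal of its $\rho\times\rho$ minors.

The module $H_i(L\otimes\oo)$ is a torsion submodule of $\coker(\partial\otimes\oo)$, and the quotient embeds in the free module $L_{i-1}\otimes\oo$. Thus it is the whole torsion submodule. Since $\partial\otimes\oo$ has rank $\rho$, the Smith normal form shows that its length is the least order of a $\rho\times\rho$ minor.
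\end{proof}

The following is Theorem \ref{thmB}, with the format made explicit.

\begin{teo}\label{teo:main}
Let $\Phi$ be a homological construction of format $\rr$ and let $c\geq0$. Suppose that
$$\ell(\Phi(G))\geq c\cdot\ell(S/J)$$
for every three-dimensional regular local ring $S$, every ideal $J\subset S$ generated by a system of parameters, and every resolution $G$ of $S/J$ of format $\rr$. Let $R$ be admissible, and let $F$ be a resolution of format $\rr$ of an $R$-module $M$ of finite length. Then
$$\ell(\Phi(F))\geq c\cdot\ell(M).$$
\end{teo}

\begin{proof}
We may assume that $M\neq0$. Approximating $c$ from below, we may also assume that $c=e/e'$ with integers $e\geq0$ and $e'>0$.

Recall that a bounded complex of finite free modules over a local ring is the direct sum of a minimal complex and of trivial complexes $0\to S\stackrel{1}{\to}S\to0$. In particular, two resolutions of the same module with the same format are isomorphic. Write $\widehat R=\oo[[x,y]]$ and $R_0=\oo[x,y]_{(\pi,x,y)}$. The module $M$ is an $R_0$-module with the same length and the same Betti numbers. Any resolution of format $\rr$ over $R_0$ becomes isomorphic to $F$ over $\widehat R$. So it suffices to prove the inequality for one resolution of format $\rr$ over $R_0$.

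Take $\Lambda$, $\gamma$ and $w$ from Theorem \ref{teo:family}, and put
$$\mathcal{R}=\Lambda[x,y]_{(\mm_\Lambda,x,y)}.$$
The map $\gamma$ extends to a local homomorphism $\mathcal{R}\to R_0$. By Lemma \ref{lem:K}(i), the minimal summand of $K(w)\otimes\mathcal{R}$ specializes to the minimal resolution of $M$. Adding trivial complexes to this summand, we obtain a complex $\mathcal{F}$ of format $\rr$ over $\mathcal{R}$ that is homotopy equivalent to $K(w)\otimes\mathcal{R}$. Then $\mathcal{F}\otimes R_0$ resolves $M$. Write $\Phi=H_i(P(-))$ and $\mathcal{P}=P(\mathcal{F})$.

We check that Lemma \ref{lem:ideal} applies to $\mathcal{P}$. Its terms are flat over $\Lambda$. For $N\geq1$, the ring $\Lambda[x,y]/(p^N,q^N)$ is finite over $\Lambda$, and it is local by Theorem \ref{teo:family}(iii). Hence
\begin{equation}\label{eq:finite}
\mathcal{R}/(p^N,q^N)=\Lambda[x,y]/(p^N,q^N).
\end{equation}
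By Lemma \ref{lem:K}(ii), each $H_j(\mathcal{P})$ is a finitely generated $\mathcal{R}$-module killed by powers of $\Delta$, $p$ and $q$. By \eqref{eq:finite}, it is finitely generated over $\Lambda$. Let $\mathfrak{a}\subset\Lambda$ be the ideal given by the lemma.

Let $\pp\subset\Lambda$ be a prime of height one containing $\Delta$, and put $M'=M(w)\otimes_\Lambda\Lambda_\pp$. Let $\nn_1,\dots,\nn_b$ be the maximal ideals of $\Lambda_\pp[x,y]$ that contain $(\pp,p,q)$. By \eqref{eq:finite}, they correspond to the primes of $\mathcal{R}\otimes_\Lambda\Lambda_\pp$ containing $(\pp,p,q)$. Both $M'$ and the homology of $\mathcal{P}\otimes_\Lambda\Lambda_\pp$ are supported at these points.

The ring $S_j=\Lambda_\pp[x,y]_{\nn_j}$ is regular of dimension three, and $\mathcal{F}\otimes S_j$ resolves $M'_{\nn_j}$ by Lemma \ref{lem:K}(i). By Theorem \ref{teo:family}(ii), this module is either zero or the quotient of $S_j$ by a system of parameters. The hypothesis therefore gives
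\begin{align*}
\ell_{\Lambda_\pp}\big(H_i(\mathcal{P}\otimes_\Lambda\Lambda_\pp)\big)
&=\sum_j[\kappa(\nn_j):\kappa(\pp)]\cdot\ell_{S_j}\big(\Phi(\mathcal{F}\otimes S_j)\big)\\
&\geq c\sum_j[\kappa(\nn_j):\kappa(\pp)]\cdot\ell_{S_j}(M'_{\nn_j})
=c\cdot\ell_{\Lambda_\pp}(M')=c\cdot\ord_\pp\Delta.
\end{align*}

Thus every $f\in\mathfrak{a}$ satisfies $e'\ord_\pp f\geq e\ord_\pp\Delta$. The same inequality is trivial at the primes of height one that do not contain $\Delta$. Since $\Lambda$ is normal, it is the intersection of its localizations at primes of height one \cite[Theorem 11.5]{Mat}, so
$$f^{e'}\in\Delta^e\Lambda\qquad\text{for all }f\in\mathfrak{a}.$$
Applying $\gamma$, we get $\ord\gamma(f)\geq c\cdot\ord\gamma(\Delta)=c\cdot\ell(M)$. By Lemma \ref{lem:ideal},
$$\ell_\oo\big(H_i(\mathcal{P}\otimes_\Lambda\oo)\big)\geq c\cdot\ell(M).$$
Finally, the homology of $\mathcal{P}\otimes_\Lambda\oo$ is supported where $\gamma(\Delta)$, $p$ and $q$ vanish, that is, only at $(\pi,x,y)$. The residue field at this point is that of $\oo$. So the left-hand side equals $\ell_{R_0}(\Phi(\mathcal{F}\otimes R_0))$, and the proof is complete.
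\end{proof}

\section{Length Inequalities}\label{sec:ineq}

We now deduce Theorem \ref{thmA}. Throughout, $R$ is an admissible ring. Any finite free presentation of an $R$-module extends to a free resolution of length three. So in each case it is enough to name the construction and to evaluate it on a resolution $G$ of $S/J$, with $S$ and $J$ as in Theorem \ref{teo:main}.

\subsection{Fitting Ideals and Conormal Modules}

\begin{teo}\label{teo:fitt}
For every $R$-module $M$ of finite length and every $k\geq1$,
$$\ell\big(R/\Fitt_0(M)^k\big)\geq\binom{k+2}{3}\ell(M).$$
\end{teo}

\begin{proof}
Apply Remark \ref{rem:module} to the quotient of $A_\rr$ by the $k$-th power of the ideal of $r_0\times r_0$ minors of $d_1$. Then $\Phi(G)=S/J^k$. Since $J$ is generated by a regular sequence of length three, $J^j/J^{j+1}$ is free of rank $\binom{j+2}{2}$ over $S/J$. Hence $\ell(\Phi(G))=\binom{k+2}{3}\ell(S/J)$, and Theorem \ref{teo:main} applies.
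\end{proof}

The case $k=1$ is the third item of Theorem \ref{thmA}. For $M=R/I$ we have $\Fitt_0(M)=I$, which gives the first item. In particular,
$$\ell(I/I^2)=\ell(R/I^2)-\ell(R/I)\geq3\,\ell(R/I).$$
The corollary in the introduction follows as well, because a $\zz_p[[x,y]]$-module of length $n$ has $p^n$ elements.

\subsection{Koszul Homology}

\begin{teo}
If $f_1,\dots,f_m$ generate an $\mm$-primary ideal $I$ of $R$, then for all $i\geq0$
$$\ell\big(H_i(f_1,\dots,f_m;R)\big)\geq\binom{m-3}{i}\ell(R/I).$$
\end{teo}

\begin{proof}
Choose a resolution of $R/I$ with $r_0=1$, $r_1=m$ and $d_1=(f_1,\dots,f_m)$. Let $P$ be the Koszul complex on the entries of the universal matrix $d_1$. It is exact when $d_1$ is surjective, and up to isomorphism it does not depend on the choice of bases. So it defines a homological construction.

For the resolution $G$, a change of basis of $S^m$ brings $d_1$ to the form $(g_1,g_2,g_3,0,\dots,0)$, where $g_1,g_2,g_3$ is a regular sequence generating $J$. Hence $\Phi(G)$ is free of rank $\binom{m-3}{i}$ over $S/J$, and Theorem \ref{teo:main} applies.
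\end{proof}

\subsection{Tor Modules and Symmetric Powers}

\begin{teo}\label{teo:tor}
For every $R$-module $M$ of finite length, every $i\geq0$ and every $k\geq1$,
$$\ell\big(\Tor_i^R(M,M)\big)\geq\binom3i\ell(M)\qquad\text{and}\qquad\ell\big(\Sym_R^kM\big)\geq\ell(M).$$
\end{teo}

\begin{proof}
For the first inequality take $P(F)=F\otimes F$. Then $\Phi(G)=\Tor_i^S(S/J,S/J)$ is free of rank $\binom3i$ over $S/J$. For the second, apply Remark \ref{rem:module} to $\Sym^k(\coker d_1)$, so that $\Phi(G)=S/J$. In both cases Theorem \ref{teo:main} applies.
\end{proof}

This completes the proof of Theorem \ref{thmA}.

\begin{rem}
Let $Z$ be a finite subscheme of a smooth threefold, with canonical module $\omega_Z$. By Theorem \ref{teo:tor}, the bicanonical module $\Sym^2\omega_Z$ studied by Jelisiejew, Ramkumar and Sammartano \cite{JRS} has length at least that of $Z$, whether or not $Z$ is smoothable.
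\end{rem}

\subsection{Dimension Four}\label{sec:four}

The restriction on the dimension in Theorem \ref{thmB} is necessary. Let $\kappa$ be a field and $R=\kappa[[x_{11},x_{12},x_{21},x_{22}]]$. Consider the classical module $M$ with $\kappa$-basis $e_1,e_2,f_1,f_2$, where $x_{ij}e_j=f_i$ and all other products of a variable and a basis vector are zero. In $\Sym^2_RM$ we have
$$f_i\cdot e_1=e_2\cdot(x_{i2}e_1)=0\qquad\text{and}\qquad f_i\cdot e_2=e_1\cdot(x_{i1}e_2)=0.$$
So the maximal ideal kills $\Sym^2_RM$, and $\ell(\Sym^2_RM)=3<4=\ell(M)$. On the other hand, $\Sym^2N\simeq N$ for every cyclic module $N$, and in particular for every complete intersection.

\begin{rem}
This example does not violate the third item of Theorem \ref{thmA}. We do not know whether $\ell(R/\Fitt_0(M))\geq\ell(M)$ holds over regular local rings of every dimension.
\end{rem}

\appendix
\section{Commuting Pairs of Matrices}\label{apdx}

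Let $\kappa$ be an algebraically closed field of any characteristic and let $n\geq1$. A pair of commuting $n\times n$ matrices makes $\kappa^n$ into a $\kappa[x,y]$-module. We call the pair good if this module is good in the sense of Section \ref{sec:div}. The first assertion below is well known, see \cite{Bar}.

\begin{lema}\label{lem:nilp}
The variety of pairs $(X,Y)$ of commuting nilpotent $n\times n$ matrices has dimension at most $n^2-1$. The pairs that are not good form a subset of dimension at most $n^2-3$.
\end{lema}

\begin{proof}
Fix the Jordan type of $X$. Suppose that it has $m_j$ blocks of size $j$, and put $b=\sum m_j$. Let $\mathfrak{c}$ be the centralizer algebra of $X$. Its quotient by its radical is the product of the algebras of $m_j\times m_j$ matrices. An element of $\mathfrak{c}$ is nilpotent if and only if its image in this quotient is nilpotent. So the nilpotent elements of $\mathfrak{c}$ form an irreducible variety of dimension $\dim\mathfrak{c}-b$. The conjugacy class of $X$ has dimension $n^2-\dim\mathfrak{c}$. Hence the pairs with $X$ of this Jordan type form an irreducible stratum of dimension $n^2-b$.

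This proves the first assertion, and the second on the strata with $b\geq3$. If $b=1$, the module is already cyclic and cocyclic over $\kappa[x]$, so it is good.

Suppose that $b=2$, with blocks of sizes $n_1\geq n_2$. The stratum contains the cyclic module $\kappa[x,y]/(x^{n_1},x^{n_2}y,y^2)$. It also contains the dual of this module, which is cocyclic. Being cyclic and being cocyclic are open conditions, and the stratum is irreducible. So the pairs that are not good form a proper closed subset of it, of dimension at most $n^2-3$.
\end{proof}

\begin{lema}\label{lem:two}
Consider the quadruples $(X,Y,X',Y')$ of $n\times n$ matrices such that $[X,Y]=[X',Y']=0$ and
$$\det(1+sX+tY)=\det(1+sX'+tY').$$
Those for which one of the two pairs is not good form a set of dimension at most $2n^2-2$.
\end{lema}

\begin{proof}
Commuting matrices can be triangularized simultaneously. So the condition on determinants says that the two modules are supported at the same points of $\kappa^2$, with the same lengths $n_1,\dots,n_b$. Fix these lengths. The points depend on $2b$ parameters.

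Given the points, each pair is determined by a decomposition of $\kappa^n$ into subspaces of dimensions $n_j$, together with a commuting nilpotent pair on each subspace. By Lemma \ref{lem:nilp}, these data depend on at most
$$\Big(n^2-\sum_jn_j^2\Big)+\sum_j(n_j^2-1)=n^2-b$$
parameters. A module is good if and only if all its local summands are good. So for a pair that is not good, the same lemma lowers the bound to $n^2-b-2$. The total is at most $2b+(n^2-b)+(n^2-b-2)=2n^2-2$.
\end{proof}

\end{document}
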